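\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tm}{\widetilde{m}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\At}{A^{\mathrm{tree}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\avg}{avg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}
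\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[GOE gap distribution for Kirchhoff Laplacians]{GOE gap distribution for Kirchhoff Laplacians\\ on expanders of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The square roots of the eigenvalues of the Kirchhoff Laplacian on a compact metric graph form a Fourier quasicrystal, and their gaps have a well-defined distribution. Kottos and Smilansky predicted that for large, well connected graphs with rationally independent edge lengths this is the gap distribution of the Gaussian orthogonal ensemble (GOE).

We prove this prediction for every sequence of expanders with logarithmic girth and degrees between three and a fixed bound, and for all rationally independent lengths that are at most a constant times their mean. All local correlation functions converge to those of the GOE as well. The graph and the lengths are deterministic, and the vertex conditions are the standard ones, with their strong back-scattering. An explicit example is a sequence of Ramanujan graphs whose edge lengths are the logarithms of the first primes.
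\end{abstract}

\maketitle

\section{Introduction}
The spectrum of a compact metric graph is the basic example of a Fourier quasicrystal with positive integer coefficients, or $\N$-FQ. Alon and Vinzant \cite{AV} showed that the gaps of every one-dimensional $\N$-FQ have a limiting distribution. This paper identifies that distribution for the Kirchhoff Laplacian on large expanders of bounded degree.

\subsection{Metric graphs and Lee--Yang polynomials}
Let $\Gamma$ be a connected simple graph with $n$ edges, of lengths $\ell\in\R_+^n$. The \emph{Kirchhoff Laplacian} acts as $-d^2/dx^2$ on continuous functions whose outgoing derivatives sum to zero at each vertex. An oriented edge is called a \emph{bond}, so there are $N=2n$ bonds. A bond $x$ has an origin $o(x)$ and a reversal $\bar x$. The matrix
\[
S_{xy}=\begin{cases}\dfrac{2}{\deg o(x)}-\delta_{x\bar y}&\text{if $y$ ends at $o(x)$},\\ 0&\text{otherwise}\end{cases}
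\]
is orthogonal. Put $p_\Gamma(\mathbf z)=\det(1-\diag(\mathbf z)S)$, with one variable $z_e$ for both bonds of the edge $e$. This is a \emph{Lee--Yang polynomial}: it does not vanish when all $|z_e|<1$ or when all $|z_e|>1$. The positive eigenvalues of the Laplacian are $k_1^2\le k_2^2\le\dots$, where the $k_j$ are the positive zeros of $p_\Gamma(\exp(ik\ell))$, counted with multiplicity \cite{KoS,BK}. Kurasov and Sarnak \cite{KS} proved that the zeros of any Lee--Yang polynomial along such a line form an $\N$-FQ, and by \cite{OU,ACV} there are no other $\N$-FQs on $\R$.

\subsection{Gap distributions and random matrices}
Let $x_j=k_j\sum_e\ell_e/\pi$, so that the mean gap is one. The \emph{gap distribution}
\[
\rho_{\Gamma,\ell}=\lim_{K\to\infty}\frac1K\sum_{j=1}^K\delta_{x_{j+1}-x_j}
\]
exists \cite{BG,AV}. Kottos and Smilansky \cite{KoS} found numerically that it is close to the GOE gap distribution when $\Gamma$ is well connected and $\ell$ has $\Q$-linearly independent entries. The statement that the two agree in the limit of large graphs is the graph version of the Bohigas--Giannoni--Schmit conjecture \cite{BGS}. It is supported by non-rigorous supersymmetric calculations \cite{GA,PW}. See \cite{BeG} for a recent survey.

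The closest rigorous results concern random operators. Alon and Vinzant \cite{AV} obtain the CUE gap distribution by averaging over a Haar unitary matrix in place of $S$ and letting the lengths tend to a common value. Maltsev and Osman \cite{MO} compute mesoscopic variances for two ensembles of random quantum graphs. For the adjacency matrix of a uniformly random regular graph of fixed degree, GOE statistics were recently proved in \cite{HHW,OA1}, and a weak random potential is allowed in \cite{OA2}. In those works the graph is random. On deterministic metric expanders, quantum ergodicity is known in bounded energy windows, under a hypothesis on the limiting tree \cite{AISW}.

\subsection{Main Results}
\begin{Def}\label{def:adm}
A sequence of metric graphs $(\Gamma,\ell)$ with $n\to\infty$ is \emph{admissible} if there are constants $d,c_0,C_0>0$ such that:
\begin{enumerate}
\item all degrees lie between $3$ and $d$, and the girth is at least $c_0\log n$;
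\item the first nonzero eigenvalue of the combinatorial Laplacian of $\Gamma$ is at least $n^{-o(1)}$;
\item the lengths are $\Q$-linearly independent, and $\max_e\ell_e\le \frac{C_0}n\sum_e\ell_e$.
\end{enumerate}
\end{Def}

Let $\mathrm{Sine}_1$ be the bulk limit of the GOE, scaled to have intensity one. Let $E_1(t)$ be the probability that it has no point in $[0,t]$. Its gap distribution $\rho_{\rm GOE}$ has density $E_1''$ \cite{Me}.

\begin{thm}[GOE gap distribution]\label{thm:gaps}
Along every admissible sequence, $\rho_{\Gamma,\ell}$ converges weakly to $\rho_{\rm GOE}$.
\end{thm}

This follows from a statement about the whole spectrum.

\begin{thm}[Local statistics]\label{thm:process}
Let $X$ be uniform in $[0,K]$. As $K\to\infty$, the point process $\sum_j\delta_{x_j-X}$ converges in law to a point process $\mathcal P_{\Gamma,\ell}$. Along every admissible sequence:
\begin{enumerate}
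\item $\mathcal P_{\Gamma,\ell}$ converges in law to $\mathrm{Sine}_1$;
\item its correlation measures of every order converge vaguely to those of $\mathrm{Sine}_1$.
\end{enumerate}
\end{thm}

\begin{example}[Ramanujan graphs]
The $6$-regular graphs $X^{5,q}$ of Lubotzky, Phillips and Sarnak \cite{LPS} satisfy (1) and (2) of Definition \ref{def:adm}. Give the $n$ edges the lengths $\log2,\log3,\log5,\dots$, in any order. Then (3) holds too. We obtain an explicit sequence of $\N$-FQs whose gap distributions converge to $\rho_{\rm GOE}$.
\end{example}

\begin{remark}
The graphs need not be regular, and no lower bound on the lengths is assumed. We obtain no rate of convergence, and we do not treat graphs with short cycles.
\end{remark}

By the Kronecker--Weyl theorem, the phases $\theta_e=k\ell_e$ may be treated as independent and uniform. The problem then concerns a sparse unitary matrix on a fixed graph, with no small parameter. Adding $\pi$ to $\theta_e$ changes the sign of a wave that crosses $e$, but not that of a wave that crosses $e$ and returns. So the randomness splits into an \emph{environment}, which determines all reflection coefficients, and independent signs. We use the signs to prove a local law, and to show that on average over a mesoscopic window the eigenvectors have Gaussian fourth moments. This average just fails to control single eigenvectors. To close the gap we resample a few phases, which almost preserves the span of the window but decorrelates the eigenvectors inside it. The fourth moments then give the loop equations of the GOE.

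The only recent theorem we use is the characterization of $\mathrm{Sine}_1$ by its loop equations, due to Bourgade and Huang \cite{BH}. Several ideas are borrowed. Non-backtracking coordinates built from tree Green functions are due to Anantharaman and Sabri \cite{AS}, and the recursion on metric trees is studied in \cite{ASW}. The local law combines the tree approximation of \cite{BHY} with a diffusion equation for squared resolvent entries, as in \cite{EKYY}. Fourth moments of eigenvectors are also an input to the loop equations in \cite{HHW}, where they come from an entropy argument for random graphs. The sensitivity of eigenvectors to resampling was found for Wigner matrices in \cite{Ch,BLZ}.

Section \ref{sec:prelim} fixes notation and states the quoted results. Section \ref{sec:env} studies the environment, and Section \ref{sec:local} proves the local law. Fourth moments are treated in Section \ref{sec:meso} for windows and in Section \ref{sec:micro} for single eigenvectors. Theorems \ref{thm:gaps} and \ref{thm:process} are proved in Section \ref{sec:proof}.

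\section{Preliminaries on random phases and loop equations}\label{sec:prelim}
\subsection{Notation}
Fix an admissible sequence, scaled so that the mean length is one. Write $y\to x$ if $y$ ends at $o(x)$ and $y\ne\bar x$. A \emph{path} of length $j\ge1$ from $y$ to $x$ is a sequence $y=y_j\to\dots\to y_0=x$. In that case $y$ is $j$ steps \emph{behind} $x$. The distance between two bonds is the graph distance between their origins. A function on edges is also regarded as a function on bonds and as a diagonal matrix. A vector $f\in\C^N$ has blocks $f(e)\in\C^2$, a matrix $G$ has $2\times2$ blocks $G_{ee'}$, and $\Pi_e$ is the projection onto the block $e$. The average over edges is $\avg_e$.

Fix $D\ge100$, as large as we please. Constants $c,C>0$ may depend on $d,c_0,C_0,D$. We write $a\lesssim b$ for $|a|\le N^{o(1)}b$. A quantity is \emph{negligible} if it is $O(N^{-c})$, and for matrices this is meant entrywise. We use scales $L=N^\delta$ with $\delta>0$ fixed and sufficiently small. The exponent of a negligible quantity never depends on $\delta$, so we may assume that such a quantity is $O(L^{-100})$. Finally, fix $\kappa_0>0$ such that $T=\lfloor\kappa_0\log N\rfloor$ satisfies $d^T\le N^{1/100}$ and the girth exceeds $20T$.

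\subsection{The random unitary matrix}
Let $\theta$ be uniform in $(\R/4\pi\Z)^n$. Let $J$ be the matrix of the reversal $x\mapsto\bar x$, and let $O$ be block diagonal with blocks $\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\ i&-i\end{smallmatrix}\right)$. Since $S^\top=JSJ$ and $\bar O=OJ$, the unitary matrix
\[
U=U(\theta)=Oe^{i\theta/2}Se^{i\theta/2}O^*
\]
is symmetric. Also $\det(1-U)=p_\Gamma(\exp(i\theta))$. Write its eigenvalues as $e^{i\lambda_j/N}$ with $\lambda_j\in(-\pi N,\pi N]$. Choose real eigenvectors $\varphi_j$, orthonormal for $\ip fh=\frac1N\sum_xf(x)h(x)$.

Adding $\phi$ to all phases preserves the law of $\theta$ and multiplies $U$ by $e^{i\phi}$. We call this \emph{rotation invariance}, and we choose the eigenbasis measurably and invariantly under these rotations. Put $G(z)=(1-zU)^{-1}$. For $z=e^{-L/N}$,
\begin{equation}\label{eq:poisson}
P:=G+\bar G-1=\sum_jP_j\,\varphi_j\varphi_j^\top,\qquad P_j\ge \frac{c\,\omega_j}{L},\qquad \omega_j:=\frac{L^2}{L^2+\lambda_j^2}.
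\end{equation}

\subsection{Quoted results}
We use three classical inequalities. The first is McDiarmid's bounded differences inequality. The second is Bonami's inequality: a polynomial $f$ of degree at most two in independent uniform signs has $\|f\|_p\le C_p\|f\|_2$. For both see \cite{BLM}. The third is the Poincar\'e inequality $\|f-\E f\|_p\le C_p\|\,|\nabla f|\,\|_p$ on a product of circles, with $C_p$ independent of the dimension. It follows from the Gaussian case \cite{Pi} by a Lipschitz change of variables.

A \emph{Nevanlinna function} is a holomorphic map from the upper half-plane to its closure. We extend it by $s(\bar w)=\overline{s(w)}$ and write $s[w,w']=\frac{s(w)-s(w')}{w-w'}$.

\begin{thm}[Bourgade--Huang {\cite[Theorem 1.9]{BH}}]\label{thm:BH}
Let $s=s_N$ be random Nevanlinna functions whose representing measures are locally finite sums of unit masses, and such that each $s_N(w)$ has all moments. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\C\setminus\R$,
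\begin{equation}\label{eq:loop}
\E\Big[\big(s(w_1)^2+\tfrac14+s'(w_1)\big)\prod_{j=2}^ps(w_j)+2\sum_{j=2}^p\partial_{w_j}s[w_1,w_j]\prod_{l\ne1,j}s(w_l)\Big]\longrightarrow0 .
\end{equation}
Then the representing measures converge in law, for the vague topology, to $\mathrm{Sine}_1$ dilated by $2\pi$.
\end{thm}
This is the case $\beta=1$ of the cited theorem, with no exceptional event, applied to $2s_N(2w)$.

\section{Reflection coefficients and the environment}\label{sec:env}
Define $r^{(j)}_x$ in the unit disk, and $m^{(j)}_x,\tm^{(j)}_x$ in the right half-plane, by $r_x^{(0)}=0$ and
\begin{equation}\label{eq:rec}
m_x^{(j)}=\frac{1-r_x^{(j)}}{1+r_x^{(j)}},\qquad \tm_x^{(j)}=\frac{1-e^{2i\theta_x}r_x^{(j)}}{1+e^{2i\theta_x}r_x^{(j)}},\qquad m_x^{(j+1)}=\sum_{y\to x}\tm_y^{(j)} .
\end{equation}
Thus $r^{(j)}_x$ is the reflection coefficient of the tree of depth $j$ behind $x$. For $j\le T+1$ it does not depend on $\theta_x$. Suppressing indices, put
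\[
q=2\,\frac{1+|r|^2}{1-|r|^2}=\frac{1+|m|^2}{\re m}=\frac{1+|\tm|^2}{\re\tm}.
\]

\begin{lem}[Total reflection is rare]\label{lem:tails}
For $j\le T+1$ we have $q^{(j)}_x\le2d^j$, and $\E(q_x^{(j)})^p\le C_p$ for all $p$.
\end{lem}
\begin{proof}
Write the last equation of \eqref{eq:rec} as $m=\tm_1+\dots+\tm_k$, with $2\le k<d$ independent summands. Put $v_i=1+|\tm_i|^2$, so that $\re\tm_i=v_i/q_i$. Then
\begin{equation}\label{eq:qbound}
q\le k\sum_iv_i\Big/\sum_i\frac{v_i}{q_i}\le k\max_iq_i ,
\end{equation}
which gives the first claim. Given $q_1,\dots,q_k$, we have $\tm_i=(1-\xi_i|r_i|)/(1+\xi_i|r_i|)$ with $\xi_i$ independent and uniform on the circle. So, conditionally, $\E\re\tm_i=1$, the law of $\tm_i$ is invariant under conjugation, and $v_i=2(1+|r_i|^2)/|1+\xi_i|r_i||^2$ satisfies $\P(v_i>s)\le Cs^{-1/2}$.

(First moment) Averaging over the $k$ conjugations removes the cross terms of $(\im m)^2$. Conditionally on the $q_i$, this gives
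\[
\E q=\E\frac{1+\sum_i(\im\tm_i)^2}{\sum_i\re\tm_i}+k\le\E Q+k,\qquad Q:=\frac{\sum_iv_i-1}{\sum_iv_i/q_i}.
\]
Let $v=\sum_iv_i$. A weighted harmonic mean is at most the arithmetic mean, so $Q\le\sum_iq_i\frac{v_i}v(1-\frac1v)$. As $\min_iq_i\to\infty$, the $v_i$ converge in law to finite i.i.d.\ variables, and $\E\frac{v_i}v(1-\frac1v)$ tends to a limit smaller than $1/k$. Hence $\E Q\le\frac{1-c}k\sum_iq_i$ once $\min_iq_i$ exceeds some constant $q_*$. Otherwise $Q\le\min(\max_iq_i,q_*v)$, and $\E Q\le C(\max_iq_i)^{1/2}$. In both cases
\[
\E[q\mid q_1,\dots,q_k]\le\frac{1-c}k\sum_iq_i+C,
\]
so $\E q_x^{(j)}\le C$ by induction on $j$.

(Higher moments) Let $\Psi(s)$ be the supremum of $\P(q^{(j)}_x>s)$ over $x$, $j$ and $N$. If $v_i$ is the largest of $v_1,\dots,v_k$ and $i'\ne i$, then \eqref{eq:qbound} gives $q\le k^2\min(q_i,v_iq_{i'})$. The tail bound for $v_i$, the independence of $q_i$ and $q_{i'}$, and the first moment bound give $\Psi(s)\le Cs^{-1/2}\Psi(s/d^2)$. By iteration, $\Psi$ decays faster than any power.
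\end{proof}

Given a path $y_s\to\dots\to y_0$ and depths $j_1,\dots,j_s\le T$, define its \emph{weight} as
\[
\prod_{i=1}^s\frac{\re\tm^{(j_i)}_{y_i}}{\sum_{y\to y_{i-1}}\re\tm_y^{(j_i)}} .
\]

\begin{lem}[Weights decay]\label{lem:paths}
If $s\le T$ and $\epsilon>0$ is small, the weight exceeds $(1+\epsilon^2)^{-s/2}$ with probability at most $(C\epsilon)^{s/2}$.
\end{lem}
\begin{proof}
Choose $y_i'\to y_{i-1}$ with $y'_i\ne y_i$. Call $i$ bad if $\re\tm^{(j_i)}_{y_i}>1/\epsilon$ or $\re\tm^{(j_i)}_{y_i'}<\epsilon$. If $i$ is not bad, the $i$-th factor is at most $(1+\epsilon^2)^{-1}$. In the tree of depth $2T$ behind $y_0$, condition on the phases strictly behind $y_i$. They determine which $i'>i$ are bad. Conditionally, $\E\re\tm_{y_i}^{(j_i)}=1$ and $\E(\re\tm_{y_i'}^{(j_i)})^{-1}\le C$, so $i$ is bad with probability at most $C\epsilon$. Now sum over the possible sets of at least $s/2$ bad indices.
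\end{proof}

Rotations of the disk preserve the metric $2|dr|/(1-|r|^2)=|dm|/\re m$. So if $y$ is $s\le j$ steps behind $x$, the chain rule gives
\begin{equation}\label{eq:deriv}
|\partial r_x^{(j)}/\partial\theta_y|\le q_y^{(j-s)}\,\mathfrak w(y),
\end{equation}
where $\mathfrak w(y)$ is the weight of the path from $y$ to $x$ with depths $j_i=j-i$. For fixed $s$ these weights sum to one.

From now on an omitted superscript means $j=T$. We call $(e^{2i\theta_e})_e$ the \emph{environment}. Let $\varepsilon_e=1$ if $\theta_e\in[0,\pi)+2\pi\Z$, and $\varepsilon_e=-1$ otherwise. Given the environment, these \emph{signs} are independent and uniform.

\begin{Def}
Let $u_x$ be the number of modulus one with the same argument as $e^{i\theta_x}(1+r_x)/(1+e^{2i\theta_x}r_x)$. Define three matrices, supported on the pairs with $y\to x$, by
\[
M_{xy}=\frac{\re\tm_y}{\sum_{y'\to x}\re\tm_{y'}},\qquad B_{xy}=\sqrt{M_{xy}}\,u_y,\qquad \tM_{xy}=M_{xy}u_y^2 .
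\]
Let $\vartheta(s)$ be the largest product of the numbers $|B_{xy}|$ along a path of length at least $s$, with $\vartheta(0)=1$. Let $\rr$ be the block diagonal matrix whose only nonzero entries are $\rr_{x\bar x}=r_x$, and put
\[
g_e=\big(O(1-e^{i\theta}\rr)^{-1}O^*\big)_{ee},\qquad\Sigma_e=2\re g_e-1,\qquad\alpha_e=\im g_e .
\]
\end{Def}
The matrix $M$ is stochastic. The quantities $M$, $\tM$ and $\varepsilon_xu_x$ depend only on the environment. The matrix $g_e$ is symmetric, and $\E g_e=1$ by the mean value property in $e^{i\theta_e}$. Hence the constants
\[
a_1=\E\avg_e(\Tr\Sigma_e)^2,\qquad a_2=\E\avg_e\Tr\Sigma_e^2
\]
lie in $[2,C]$.

\begin{prop}[Good environments]\label{prop:good}
With probability at least $1-N^{-D-2}$ the environment is \emph{good}, meaning that:
\begin{enumerate}
\item[(G1)] $q_x\lesssim1$ for all $x$;
\item[(G2)] $m_x-\sum_{y\to x}\tm_y$ is negligible for all $x$;
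\item[(G3)] for each fixed $\kappa>0$ and large $N$, $\vartheta(\kappa\log N)\le N^{-\kappa'}$, where $\kappa'>0$ depends only on $\kappa,\kappa_0,d,D$;
\item[(G4)] the averages over $e$ of $\Tr g_e$, $\ell_e\Tr\Sigma_e$, $(\Tr\Sigma_e)^2$ and $\Tr\Sigma_e^2$ differ negligibly from $2$, $2$, $a_1$ and $a_2$, and $\sum_x|1-u_x^2u_{\bar x}^2|^2\ge cN$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{lem:tails} gives (G1), also at depth $T+1$. Lemma \ref{lem:paths}, with $\epsilon$ small in terms of $\kappa$ and $D$, and a union bound over at most $Nd^s$ paths give (G3).

For (G2), regard $r_x^{(T+1)}$ as a function of the variables $e^{2i\theta_y}$ with $y$ exactly $T$ steps behind $x$. It is holomorphic on the closed polydisk and equals $r_x^{(T)}$ at the origin, so its mean is $r_x^{(T)}$. By \eqref{eq:deriv} its squared gradient is at most $C\max_y\mathfrak w(y)$. By Lemma \ref{lem:paths} this is negligible outside an event of probability $N^{-D-5}$. The Poincar\'e inequality gives $\E|r^{(T+1)}_x-r_x^{(T)}|^p\le C_pN^{-D-5}$ for a large constant $p$. Now use Markov's inequality at level $N^{-1/p}$, and (G1).

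The summands in (G4) depend only on the environment and are $O(d^{2T})$, and each phase affects $O(d^T)$ of them. By McDiarmid's inequality the averages are within $N^{-1/4}$ of their means, outside an event of probability $e^{-N^c}$. Finally, $u_x^2$ is a unimodular constant times the Blaschke factor $(\xi+\bar r_x)/(1+\xi r_x)$ in $\xi=e^{2i\theta_x}$. Hence $\E|1-u_x^2u_{\bar x}^2|^2\ge2\E(1-|r_x|)\ge c$.
\end{proof}

For a matrix $X$ write $X_*=(1+X)/2$. If $h=Xh+h^\times$, then for every $n_0$,
\begin{equation}\label{eq:lazy}
h=X_*^{n_0}h+\tfrac12\sum_{j<n_0}X_*^jh^\times .
\end{equation}
For $X=M$ the same implication holds with $\le$ in place of both equalities.

\begin{lem}[Mixing]\label{lem:mix}
In a good environment there are $n_0\in[T,N^{o(1)}]$ and a probability vector $\hat\pi\lesssim1/N$ such that, for $t\in[0,1]$,
\[
(M_*^{n_0})_{xy}=\hat\pi_y+O(N^{-10}),\qquad\big((t^2\tM)_*^{n_0}\big)_{xy}=O(N^{-10}).
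\]
The column sums of $M^j$ are $\lesssim1$ for $j\le2n_0$.
\end{lem}
\begin{proof}
Put
\[
\pi_x=\frac{4\re\tm_x\re m_{\bar x}}{|\tm_x+m_{\bar x}|^2}=\frac{(1-|r_x|^2)(1-|r_{\bar x}|^2)}{|1-e^{2i\theta_x}r_xr_{\bar x}|^2}=\pi_{\bar x}.
\]
By (G1), the $\pi_x$ and the nonzero $M_{xy}$ lie in $[N^{-o(1)},1]$. For a vertex $v$, let $m_v$ be the sum of $\tm_y$ over the bonds ending at $v$. Suppose $y\to x$ at $v$. By (G2), up to negligible relative errors, $\pi_xM_{xy}=4\re\tm_{\bar x}\re\tm_y/|m_v|^2$, and therefore $\sum_x\pi_xM_{xy}=\pi_y$. This proves the claim on column sums.

Let $\chi=1$ if $X=M$, and $\chi=u^2$ if $X=\tM$. Jensen's inequality and the parallelogram law give
\[
\|X_*f\|^2_{\ell^2(\pi)}\le(1+O(N^{-c}))\|f\|_{\ell^2(\pi)}^2-N^{-o(1)}\mathcal E,\qquad\mathcal E:=\sum_{y\to x}|f(x)-\chi_yf(y)|^2 .
\]
At a vertex of degree at least three, the relation $y\to x$ connects all incoming and outgoing bonds. So there is a function $F$ on the vertices with
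\[
\sum_x\big(|f(x)-F_{o(x)}|^2+|\chi_xf(x)-F_{o(\bar x)}|^2\big)\le C\mathcal E,\quad\text{and hence}\quad\sum_x|F_{o(\bar x)}-\chi_xF_{o(x)}|^2\le C\mathcal E .
\]
If $\chi=1$, the spectral gap of $\Gamma$ shows that the squared distance from $f$ to the constants is $\lesssim\mathcal E$. If $\chi=u^2$, it shows the same for $|F|$. In this case also $\sum_x|1-\chi_x\chi_{\bar x}|^2|F_{o(x)}|^2\le C\mathcal E$, so (G4) gives $\|f\|^2\lesssim\mathcal E$.

Thus $\tM_*$ has norm at most $1-N^{-o(1)}$ on $\ell^2(\pi)$, and so does $M_*$ on the quotient by the constants. The same bound holds for $(t^2\tM)_*=t^2\tM_*+(1-t^2)/2$. Choose $n_0$ accordingly, and let $\hat\pi$ be any row of $M_*^{n_0}$. The column sums give $\hat\pi\lesssim1/N$.
\end{proof}

\section{The local law}\label{sec:local}
In this section a good environment is fixed, and $z=e^{-L/N}$. For random variables we write $a\prec b$ if $|a|\le N^\epsilon b$ with conditional probability $1-O(N^{-D'})$, for all fixed $\epsilon,D'>0$, uniformly in the environment and in all indices.

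\subsection{Removing the back-scattering}
Put $\zeta=ze^{i\theta}$ and $\Delta_x=1-\zeta_x^2r_xr_{\bar x}$. For $t\in[-1,1]$, let $\fg_t$ be block diagonal with
\[
(\fg_t)_{xx}=t\zeta_x/\Delta_x,\qquad(\fg_t)_{x\bar x}=\zeta_x^2r_x/\Delta_x ,
\]
so that $\fg_{\pm1}=(\pm\zeta^{-1}-\rr)^{-1}$. Let $\gamma_x=(1+m_x)/(2\sqrt{\re m_x})$, so that $|\gamma_x|^{-2}=1-|r_x|^2$. For $t\in[0,1]$ define
\[
X=\big(1-(S-\rr)\fg_t\big)^{-1}(S-\rr),\qquad A=\gamma XJ\gamma .
\]
The parameter $t$ serves only for a continuity argument. Let $H_{xy}=m_v/(2\sqrt{\re m_x\re m_y})$ if $x\ne y$ have the same origin $v$, and $H_{xy}=0$ otherwise. Write $\|A\|_{\max}$ for the largest modulus of an entry.

\begin{lem}\label{lem:A}
The matrix $A$ is well defined and symmetric. Moreover:
\begin{enumerate}
\item $\sum_x|A_{xy}|^2\lesssim\frac NL(1+\|A\|_{\max})$. In particular $\|A\|_{\max}\lesssim N$.
\item $A=H+tBA+O(N^{-c}(1+\|A\|_{\max}))$ entrywise.
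\item If $A^\sharp$ is obtained by changing some signs, then $A^\sharp-A=A^\sharp ZA$. The only nonzero entries of $Z$ are $Z_{x\bar x}\lesssim1$, for $x$ on the changed edges.
\item For $t=1$,
\[
G(z)_{ee'}=\delta_{ee'}g_e+V_eA_{ee'}V_{e'}^\top+O(N^{-c}(1+\|A\|_{\max})).
\]
Here $V_e\lesssim1$ depends only on the environment and on $\theta_e$, and $V_eV_e^*=\Sigma_e$.
\end{enumerate}
\end{lem}
\begin{proof}
(Proof of (1)) Suppose $\psi=(S-\rr)(\fg_t\psi+\sigma)$, where $\sigma$ is zero or a coordinate vector. Put $a=\fg_t\psi+\sigma$ and $b=Sa=\psi+\rr a$. With $\psi$ fixed, the function
\[
t'\mapsto\|\psi+\rr\fg_{t'}\psi\|^2-\|\fg_{t'}\psi\|^2
\]
is concave, because $\|\rr\|\le1$. At $t'=\pm1$ it equals $(1-z^2)\|\psi+\rr\fg_{\pm1}\psi\|^2$, which is at least $\frac14(1-z^2)\|\psi\|^2$. Since $\|a\|=\|b\|$, its value at $t$ is zero if $\sigma=0$, and is $\lesssim1+\max|\psi|$ otherwise. This proves invertibility and (1). Symmetry holds because $S$, $\rr$ and $\fg_t$ all satisfy $Y^\top=JYJ$.

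(Proof of (2)) From $\psi_{\bar y}=b_{\bar y}-r_{\bar y}a_y$ we get
\[
a_y=\zeta_y^2r_yb_{\bar y}+\iota_y,\qquad\iota_y:=t\zeta_y\psi_y+\Delta_y\sigma_y .
\]
Replacing $z$ by $1$ causes errors of the permitted size, so we do this. At a vertex $v$, the equation $b=Sa$ says that $f=a_y+b_{\bar y}$ is the same for all $y$ ending at $v$, and that the numbers $b_{\bar y}-a_y=\tm_yf-(1+\tm_y)\iota_y$ sum to zero. So $m_vf=\sum_y(1+\tm_y)\iota_y$. For $o(x)=v$,
\[
(1+m_x)\psi_x=m_xf+b_x-a_{\bar x}=(m_x+\tm_{\bar x})f-(1+\tm_{\bar x})\iota_{\bar x}.
\]
By (G2) the right side is $\sum_{y\to x}(1+\tm_y)\iota_y$, up to a permitted error. Now (2) follows from (G2) and the identities
\[
e^{i\theta_y}\frac{1+\tm_y}{1+m_y}=u_y\sqrt{\frac{\re\tm_y}{\re m_y}},\qquad\Delta_y(1+\tm_y)=\frac{2(\tm_y+m_{\bar y})}{1+m_{\bar y}} .
\]
They also show that, with $\tau_y=\tau_{\bar y}=e^{i\theta_y}/(\Delta_y\gamma_y\gamma_{\bar y})$,
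\begin{equation}\label{eq:BH}
B_{xy}=H_{x\bar y}\,\tau_y\,(1+O(N^{-c})).
\end{equation}

(Proof of (3) and (4)) These are the resolvent identities $X^\sharp-X=X^\sharp(\fg_t^\sharp-\fg_t)X$ and $(\zeta^{-1}-S)^{-1}=\fg_1+\fg_1X\fg_1$. In (4), $V_e$ is the block of $e^{i\theta/2}O(1-e^{i\theta}\rr)^{-1}\gamma^{-1}$. The equality $V_eV_e^*=\Sigma_e$ is the identity
\[
(1-Y)^{-1}(1-YY^*)(1-Y^*)^{-1}=(1-Y)^{-1}+(1-Y^*)^{-1}-1
\]
for $Y=e^{i\theta}\rr$.
\end{proof}

\subsection{Comparison with the tree}
Define
\[
\At=\sum_{j=0}^{T-1}t^jB^jH,\qquad R=A-\At,\qquad\Lambda=\|R\|_{\max}.
\]
The entry $\At_{xy}$ vanishes unless there is a path of some length $j\le T$ from $\bar y$ to $x$. Such a path is unique, and then $\At_{xy}\lesssim\vartheta(j-1)$. By \eqref{eq:BH}, $\At$ is symmetric up to a negligible error. So when $\Lambda\le1$, Lemma \ref{lem:A}(2) and (G3) show that
\begin{equation}\label{eq:R}
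R-tBR\quad\text{and}\quad R-tRB^\top\quad\text{are negligible}.
\end{equation}

A \emph{layer} is a set $I$ of bonds, disjoint from $\bar I$, such that no path of length at most $T$ leads from $I\cup\bar I$ to $I$. For $s\le T$, the bonds $s$ steps behind a given bond form a layer, and so do the bonds entering a ball of radius $s$.

\begin{lem}[Signs on a layer]\label{lem:layer}
Let $I$ be a layer with $|I|\le L^{1/20}$. Let $R^+$ be obtained from $R$ by setting all signs on $I$ to $+1$. If $\Lambda\le L^{-1/4}$, then for $w\in I$ and all $y$,
\[
R^+_{wy}-R_{wy}\lesssim|I|^2\Lambda\max_{w'\in I\cup\bar I}|A_{w'y}| .
\]
If $y\in I$, the maximum is at most $\Lambda$.
\end{lem}
\begin{proof}
Let $Y=I\cup\bar I$. The entry $\At_{wy}$ does not involve the signs on $I$. The matrix $\At_{YY}$ is supported on $\bar I\times\bar I$, so $(Z\At_{YY})^2=0$ and $\|(1-Z\At_{YY})^{-1}\|\lesssim|I|$. Since $|I|^2\Lambda\le L^{-1/10}$, the same bound holds with $A_{YY}$ in place of $\At_{YY}$. By Lemma \ref{lem:A}(3), $A^+_{wy}-A_{wy}=A_{wY}(1-ZA_{YY})^{-1}ZA_{Yy}$. Finally, $A_{wY}=R_{wY}$.
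\end{proof}

\begin{thm}[Local law]\label{thm:local}
In a good environment, $\Lambda\prec L^{-1/2}$.
\end{thm}
\begin{proof}
At $t=0$ the quantity $\Lambda$ is negligible. It is $N^C$-Lipschitz in $t$, since $\partial_tX=X(\partial_t\fg_t)X$. By a union bound over a fine grid of values of $t$, it suffices to prove $\Lambda\prec L^{-1/2}$ on the event $\Lambda\le L^{-1/4}$, for each $t$. All estimates below are restricted to this event.

By (G3) we can choose successively $s_i=\lfloor\kappa_i\log N\rfloor$ for $i=1,\dots,4$, with $0<\kappa_i\le\kappa_{i-1}/10$, such that
\[
d^{100s_1}\le L,\qquad\vartheta(s_i/2)\le d^{-10s_{i+1}}\quad(i=1,2,3).
\]
Let $\nu=\max(d^{-s_4},\vartheta(s_4))$, which is at most a fixed negative power of $N$.

We will repeatedly bound a sum over a layer in three steps. First replace $R$ by $R^+$, using Lemma \ref{lem:layer}. The sum is then a polynomial of degree at most two in the signs on the layer, with coefficients independent of those signs. By Bonami's inequality it is $\prec$ the $\ell^2$ norm of its coefficients. Finally, replace $R^+$ by $R$ in that norm.

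(Averages of squares) Fix $y$ and let $h(x)=|R_{xy}|^2$. We claim that
\begin{equation}\label{eq:avg1}
M^{s_2}h\prec L^{-1}+\nu\Lambda^2 .
\end{equation}
By \eqref{eq:R}, $h\le Mh+h^\times$ up to a negligible error, where
\[
h^\times(x)=\sum_{w\ne w'}B_{xw}\overline{B_{xw'}}\,R_{wy}\overline{R_{w'y}}=O(\Lambda^2).
\]
Suppose that $x$ is at distance more than $s_3$ from $y$. Apply the three steps to $(M^{s_4}h^\times)(x)$, on the layer $s_4+1$ steps behind $x$. The replacement error is $\lesssim d^{2s_4}\Lambda^2(\Lambda+\vartheta(s_3/2))\lesssim\nu\Lambda^2$. The norm of the coefficients is at most $C\Lambda^2(\sum_{x'}(M^{s_4}_{xx'})^2)^{1/2}\le C\vartheta(s_4)\Lambda^2$. So $(M^{s_4}h^\times)(x)\prec\nu\Lambda^2$. By \eqref{eq:lazy},
\[
M^{s_2}h\le M^{s_2}M_*^{n_0}h+\tfrac12\sum_{j<n_0}M_*^jM^{s_2-s_4}(M^{s_4}h^\times)+O(N^{-c}).
\]
The first term is $\lesssim\frac1N\sum_xh(x)\lesssim1/L$, by Lemma \ref{lem:mix} and Lemma \ref{lem:A}(1). The stochastic matrices $M_*^jM^{s_2-s_4}$ have entries at most $\vartheta(s_2/2)^2$. So they give weight $O(\nu)$ to the $O(d^{s_3})$ bonds within distance $s_3$ of $y$. This proves \eqref{eq:avg1}.

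(Averages on the diagonal) Let $\tilde h(x)=R_{xx}$. By \eqref{eq:R}, $\tilde h=t^2\tM\tilde h+\tilde h^\times$ up to a negligible error, where $\tilde h^\times(x)=t^2\sum_{w\ne w'}B_{xw}B_{xw'}R_{ww'}$. The three steps, on the layer $s_2+1$ steps behind $x$, give $(\tM^{s_2}\tilde h^\times)(x)\prec\nu\Lambda$ for every $x$. By \eqref{eq:lazy} and Lemma \ref{lem:mix},
\begin{equation}\label{eq:avg2}
\tM^{s_2}\tilde h\prec L^{-1}+\nu\Lambda .
\end{equation}

(Distant entries) Let $x,y$ be at distance more than $s_1$, and let $I$ be the layer $s_2$ steps behind $x$. Up to a negligible error, $R_{xy}=t^{s_2}\sum_{w\in I}(B^{s_2})_{xw}R_{wy}$. The replacement error is $\lesssim|I|^3\Lambda(\Lambda+\vartheta(s_1/2))\lesssim\nu\Lambda$. The three steps and \eqref{eq:avg1} give
\[
|R_{xy}|^2\prec L^{-1}+\nu\Lambda^2 .
\]

(Nearby entries) Otherwise, let $I'$ and $I$ be the layers entering the balls of radii $s_1+2$ and $s_1+2+s_2$ around $o(x)$. Iterate \eqref{eq:R} in both indices until $I$ is reached. Up to a negligible error,
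\[
R_{xy}=\sum_{w,w'\in I}\beta_w\beta'_{w'}R_{ww'} .
\]
Here $\beta_w$ is the product of the entries of $tB$ along the path from $w$ to $x$ inside the ball, or zero if there is no such path. The numbers $\beta'_w$ are defined likewise for $y$. On each of $I$ and $I'$, both $\beta$ and $\beta'$ have $\ell^2$ norm at most one.

The terms with $w=w'$ sum to $t^{2s_2}\sum_{w\in I'}\beta_w\beta_w'(\tM^{s_2}\tilde h)(w)$, which is bounded by \eqref{eq:avg2}. To the other terms apply the three steps, with replacement error $\lesssim|I|^3\Lambda^2\lesssim\nu\Lambda$. The squared norm of the coefficients is at most $2\max_{w'}\sum_{w\in I}|\beta_w|^2|R_{ww'}|^2$. Grouping the bonds $w$ by the bond of $I'$ ahead of them bounds this by \eqref{eq:avg1}.

We have shown that $\Lambda^2\prec L^{-1}+\nu\Lambda^2$, and the theorem follows.
\end{proof}

From now on $t=1$. Where convenient, we extend the list $(\lambda_j,\varphi_j)$ periodically, so that the $\lambda_j$ form a $2\pi N$-periodic multiset.

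\begin{cor}\label{cor:Omega}
There is an event $\Omega$ of probability at least $1-N^{-D}$ on which the environment is good, $G(e^{-L/N})_{ee}-g_e\lesssim L^{-1/2}$ for all $e$, and
\begin{equation}\label{eq:deloc}
\sum_{j:\,|\lambda_j-\lambda|\le1}\varphi_j(x)^2\lesssim1\qquad\text{for all $x$ and all }\lambda\in\R .
\end{equation}
In particular, on $\Omega$ each unit interval contains $\lesssim1$ of the $\lambda_j$, and the entries of $G(z)$ are $\lesssim1$ for all $|z|\le e^{-1/N}$.
\end{cor}
\begin{proof}
Since $\At_{ee}=0$, the bound on $G_{ee}$ follows from Theorem \ref{thm:local} and Lemma \ref{lem:A}(4). Apply it at a scale $N^{\delta'}$ to the rotations of $\theta$ by $2\pi j/N$, $1\le j\le N$. By \eqref{eq:poisson}, the left side of \eqref{eq:deloc} is $\lesssim N^{\delta'}$ outside an event of probability $2N^{-D-1}$. Let $\delta'\to0$ slowly.
\end{proof}

In the next two sections all random variables are $O(N^{20})$. So the complement of $\Omega$ can be ignored in expectations, and we do so without further comment.

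\section{Fourth moments in a window}\label{sec:meso}
Let $f\cdot h$ be the bilinear dot product on $\C^2$. The deterministic multilinear form
\begin{align*}
W(f_1,f_2,f_3,f_4)={}&\avg_e\,(f_1(e)\cdot f_2(e))\,(f_3(e)\cdot f_4(e))-a_1\ip{f_1}{f_2}\ip{f_3}{f_4}\\
&-a_2\ip{f_1}{f_3}\ip{f_2}{f_4}-a_2\ip{f_1}{f_4}\ip{f_2}{f_3}
\end{align*}
measures the failure of Wick's rule for blocks with covariances $\Sigma_e$. Let $\chi_e$ be one of the matrices $\alpha_e,\Sigma_e$ or one of the scalars $\Tr\Sigma_e,\ell_e$, and put
\[
W_\chi(f_1,f_2)=\avg_ef_1(e)\cdot\chi_ef_2(e)-\ip{f_1}{f_2}\avg_e\Tr(\chi_e\Sigma_e).
\]
Write $W_{ijkl}=W(\varphi_i,\varphi_j,\varphi_k,\varphi_l)$, and recall the weights $\omega_j$ from \eqref{eq:poisson}.

\begin{prop}\label{prop:meso}
We have
\[
\E\sum_{i,j,k,l}\omega_i\omega_j\omega_k\omega_l\,W_{ijkl}^2\lesssim L,\qquad\E\sum_{i,j}\omega_i\omega_j\,W_\chi(\varphi_i,\varphi_j)^2\lesssim1 .
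\]
\end{prop}

The proof rests on an algebraic lemma. Fix a good environment. Choose $s_0=\lfloor\kappa\log N\rfloor\le T$, with $\kappa>0$ independent of $\delta$, such that $d^{s_0}\vartheta(T)^2$ is negligible. By (G3), $\vartheta(s_0)$ is negligible too.

Let $\psi_1,\dots,\psi_4$ be indeterminate functions on bonds. Each is declared \emph{plain} or \emph{conjugated}. Accordingly, let $(B^a,V^a)$ be $(B,V)$ or $(\bar B,\bar V)$, and put $f_a(e)=V_e^a\psi_a(e)$. Then $W(f_1,\dots,f_4)$ is a sum of \emph{monomials}
\[
\mathfrak c\,\psi_1(x_1)\psi_2(x_2)\psi_3(x_3)\psi_4(x_4).
\]
Each comes with one or two \emph{roots}, namely the edges over which $W$ averages. We will rewrite this sum by \emph{substitutions} $\psi_a(x)\mapsto\sum_wB^a_{xw}\psi_a(w)$, which keep the roots.

The \emph{sites} of a monomial are its roots and the edges of $x_1,\dots,x_4$. In the final sum, $\mathfrak c$ will depend only on the environment and on the phases of the sites. The \emph{mass} of a monomial is the maximum of $|\mathfrak c|$ over the signs. A sum is \emph{diffuse} if, for each edge, the monomials having it as a site have total mass $\lesssim1/N$. A monomial is \emph{odd} if one of the bonds $x_a$, called the \emph{marked} bond $w$, has two properties:
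\begin{itemize}
\item adding $\pi$ to $\theta_w$ changes the sign of $\mathfrak c$;
\item no path of length at most $s_0$ leads from $w$ or $\bar w$ to any of $x_1,\dots,x_4$.
\end{itemize}
The same definitions apply to $W_\chi(f_1,f_2)$, with two factors.

\begin{lem}\label{lem:odd}
By $N^{o(1)}$ rounds of substitutions, each applied to a diffuse sum, $W(f_1,\dots,f_4)$ can be turned into a diffuse sum of odd monomials plus a sum of negligible mass. The same holds for $W_\chi(f_1,f_2)$.
\end{lem}
\begin{proof}
Write $\equiv$ for equality up to substitutions, odd monomials and negligible mass, after averaging over the roots. Put $\varpi_{ab}=\sum_y\hat\pi_y\psi_a(y)\psi_b(y)$ if exactly one of $\psi_a,\psi_b$ is conjugated, and $\varpi_{ab}=0$ otherwise.

(Two factors on one bond) Suppose that $\psi_a$ and $\psi_b$ sit at a bond $x$ which lies on a root or at most $T$ steps behind one. Suppose that the other two factors, if present, are in one of these positions:
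\begin{enumerate}
\item[(i)] both at $\bar x$, or both at one other bond that ends at the same vertex as $x$;
\item[(ii)] on an edge which is summed over independently of $x$, with weights $\lesssim1/N$.
\end{enumerate}
We claim that $\psi_a(x)\psi_b(x)$ may be replaced by $\varpi_{ab}$. Substitution turns $h=\psi_a\psi_b$ into $Xh+h^\times$, where $X$ is $M$, $\tM$ or the conjugate of $\tM$, and
\[
h^\times(x')=\sum_{w\ne w'}B^a_{x'w}B^b_{x'w'}\psi_a(w)\psi_b(w').
\]
Use \eqref{eq:lazy}. By Lemma \ref{lem:mix} its first term is $\varpi_{ab}$, up to negligible mass. The rest is a combination of terms $X^j_{xx'}h^\times(x')$, with coefficients whose sum over $j$ is at most $n_0$. The matrix $X$ contains no signs, and each monomial of $h^\times(x')$ contains $\varepsilon_w$ once. Mark $w$.

If $j\le T$, then $w$ is not on the root ahead of $x$. In position (i), all sites then lie in a tree, and the edge of $w$ is behind none of the factors. So the monomial is odd. If $j>T$, then $|X^j_{xx'}|\le\vartheta(T)^2$, and the monomial is odd unless $x'$ is one of the $O(d^{s_0})$ bonds near the roots or the other factors. In position (ii), we also exclude $O(d^{s_0})$ values of the independent edge. The excluded mass is negligible, which proves the claim.

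(Four factors on one bond) Let $\Phi(x)=\prod_a\psi_a(x)-\sum\varpi_{ab}\varpi_{a'b'}$, where the sum is over the three pairings of $\{1,2,3,4\}$. Substitute in all four factors, moving them to bonds $w_1,\dots,w_4\to x$. If some bond occurs an odd number of times, the monomial is odd. If the $w_a$ form two pairs on different bonds $w,w'$, apply the previous step twice, first in position (i) and then in position (ii). This gives $M_{xw}M_{xw'}\varpi_{ab}\varpi_{a'b'}$.

Now $\sum_{w\ne w'}M_{xw}M_{xw'}=1-\sum_wM_{xw}^2$. Also $\prod_aB^a_{xw}=M_{xw}^2$ whenever some pairing has $\varpi_{ab}\varpi_{a'b'}\ne0$. Therefore
\[
\Phi(x)\equiv\sum_w\Big(\prod_aB^a_{xw}\Big)\Phi(w).
\]
These coefficients contain no signs and have modulus $M_{xw}^2$. Start at a root and iterate $T$ times. The remaining coefficients have total modulus $\sum_w((M^{T})_{xw})^2\le\vartheta(T)^2$. Hence $\Phi(x)\equiv0$.

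(Factors on one root) For bonds $x_a$ on a root $e$, we obtain
\[
\psi_a(x_a)\psi_b(x_b)\equiv\delta_{x_ax_b}\varpi_{ab},\qquad\prod_{a=1}^4\psi_a(x_a)\equiv\sum_{\text{pairings}}\delta_{x_ax_b}\delta_{x_{a'}x_{b'}}\varpi_{ab}\varpi_{a'b'} .
\]
Indeed, if one bond of $e$ carries exactly one factor, a single substitution in that factor gives odd monomials, apart from negligible mass in position (ii). The other cases were treated above.

When $\varpi_{ab}\ne0$ we have $V_e^a(V_e^b)^\top=\Sigma_e$, because $\Sigma_e$ is real. So (G4) gives $\ip{f_a}{f_b}\equiv\varpi_{ab}$. Likewise, the first terms of $W$ and $W_\chi$ become
\[
a_1\varpi_{12}\varpi_{34}+a_2\varpi_{13}\varpi_{24}+a_2\varpi_{14}\varpi_{23}\qquad\text{and}\qquad\varpi_{12}\avg_e\Tr(\chi_e\Sigma_e).
\]
Thus $W\equiv0$ and $W_\chi\equiv0$.

(Diffuseness) Every sum above splits into $N^{o(1)}$ sums of the following form. The summation indices are the vertices of a forest of bounded size. Each component carries a factor $\lesssim1/N$, from a root or from $\hat\pi$. Each link carries a kernel bounded by a power of $M$, by the indicator of $y\to x$, or by the indicator of lying on the same edge. These kernels have row and column sums $\lesssim1$. Fixing one site and summing over all other indices gives $\lesssim1/N$.
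\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meso}]
Consider four factors $P$ from \eqref{eq:poisson}. Let one copy of $W$ act on their row indices and another on their column indices, and call the result $\mathcal W$. Then $\mathcal W=\sum P_iP_jP_kP_lW_{ijkl}^2$. So it suffices to show that $\mathcal W$ has mean $\lesssim L^{-3}$ in a good environment.

By Theorem \ref{thm:local}, $\|A\|_{\max}\prec1$. Insert Lemma \ref{lem:A}(4). Terms in which the two copies of $W$ share a root have mass $\lesssim1/N$. So, with negligible error, each $P_{ee'}$ may be replaced by $V_eA_{ee'}V_{e'}^\top$ plus its conjugate. Expand, and fix which of the four factors are conjugated.

Apply Lemma \ref{lem:odd} to the row indices and then, as $A$ is symmetric, to the column indices. By Lemma \ref{lem:A}(2), a substitution is correct up to a negligible error unless the two indices of that factor have the same origin. Such terms have mass $\lesssim1/N$, by diffuseness. For the same reason we may discard all pairs of monomials that have sites within distance $s_0+3$ of each other.

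What remains is a sum, of total mass $\lesssim1$, of terms $\mathfrak c\,\mathfrak c'\,\mathcal A$. Here $\mathcal A$ is a product of four entries $A_{x_ax_a'}$ or their conjugates, and $\mathfrak c\,\mathfrak c'$ is odd in the sign of each of the two marked bonds $w,w'$. Let $\nabla_wf$ be the change in $f$ when $\pi$ is added to $\theta_w$. Then
\[
\E[\mathfrak c\,\mathfrak c'\mathcal A]=\tfrac14\E[\mathfrak c\,\mathfrak c'\,\nabla_w\nabla_{w'}\mathcal A].
\]
Consider the entries of $A$ that join $x_a$ to $x_a'$, or either of them to a marked edge, or one marked edge to the other. Their tree parts are $\lesssim\vartheta(s_0)$. By Theorem \ref{thm:local} they are $\prec L^{-1/2}$, for all four values of $(\varepsilon_w,\varepsilon_{w'})$. Lemma \ref{lem:A}(3), used once or twice, gives
\[
\nabla_wA_{x_ax_a'}\prec L^{-1},\qquad\nabla_{w'}A_{x_ax_a'}\prec L^{-1},\qquad\nabla_w\nabla_{w'}A_{x_ax'_a}\prec L^{-3/2}.
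\]
By the product rule, $\nabla_w\nabla_{w'}\mathcal A\prec L^{-3}$. Since $\|A\|_{\max}\lesssim N$ always holds, these bounds pass to expectations. For $W_\chi$ there are two factors, and the same argument gives $L^{-2}$, as required.
\end{proof}

\section{Fourth moments of single eigenvectors}\label{sec:micro}
The window contains about $L$ eigenvectors, so Proposition \ref{prop:meso} still allows every $W_{iiii}$ to be of order one. We rule this out by resampling. Let $k=\lfloor N^\delta\rfloor$ with $\delta$ small, and let $F$ be a uniformly random set of $k$ edges. Obtain $\theta'$ from $\theta$ by resampling the phases on $F$ independently. In this section primes refer to $\theta'$, and we work on $\Omega$ for all phase vectors involved.

\begin{lem}[Resampling decorrelates eigenvectors]\label{lem:noise}
We have
\[
\E\sum_{|\lambda_i|\le1}\max_j\ip{\varphi_i}{\varphi_j'}^2\lesssim k^{-1/20}.
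\]
\end{lem}
\begin{proof}
There are $\lesssim1$ terms. So it suffices to treat one vector $\psi=\varphi_i/\sqrt N$ with $|\lambda_i|\le1$, chosen as a function of $\theta$. All expectations are restricted to the event that it exists.

Let $\Theta=e^{i(\theta'-\theta)}$. The matrix $\Theta U$ is conjugate to $U(\theta')$ by a diagonal unitary matrix equal to $1$ off $F$. This changes overlaps by $\lesssim k/N$. So we must bound the largest atom $\sigma_{\max}$ of the spectral measure $\sigma$ of $\psi$ for $\Theta U$.

Put $L=k^{9/10}$, $\eta=L/N$ and $\phi_0=k^{11/10}/N$. Let $z=e^{-\eta+i\phi}$ and $G'=(1-z\Theta U)^{-1}$. An atom of mass $m$ forces $\re\psi^*G'\psi\ge cm/\eta$ on an arc of length $\eta$. Hence
\begin{equation}\label{eq:atom}
\sigma_{\max}\le\sigma(|\arg|>\phi_0)+C\Big(\eta\int_{-2\phi_0}^{2\phi_0}|\psi^*G'\psi|^2\,d\phi\Big)^{1/2}.
\end{equation}
Let $\Pi_F=\sum_{e\in F}\Pi_e$ and $U_F=(1-\Pi_F)U$. Given $\theta$ and $F$, the mean value property shows that $(\Theta U)^j$ has mean $U_F^j$ for $j\ge0$. So $G'$ has mean $G^F=(1-zU_F)^{-1}$.

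(The tail) The vectors $h_j=U_F^j\psi-U^j\psi$ satisfy $h_{j+1}=U_Fh_j-\Pi_FU^{j+1}\psi$, and the two summands are orthogonal. So $\|h_j\|^2\le j\|\Pi_F\psi\|^2\lesssim jk/N$. It follows that $\E\int(1-\re\xi^j)\,d\sigma(\xi)\lesssim k^{-1/20}$ for $0\le j\le1/\phi_0$. Averaging over these $j$ gives $\E\,\sigma(|\arg|>\phi_0)\lesssim k^{-1/20}$.

(The mean) Let $F^+=F\cup\{e\}$, with $e$ uniform outside $F$, and let $v=G^{F^+}\psi$. From $v-\psi=zU_{F^+}v$ we get $\|\Pi_{F^+}Uv\|^2\le2\re\psi^*v$. The integral of the right side over $\phi\in[0,2\pi]$ is $4\pi$. By symmetry among the edges of $F^+$,
\[
\int\E\|\Pi_eUv\|^2\,d\phi\le4\pi/k .
\]
The resolvent identity $G^F=G^{F^+}+zG^F\Pi_eUG^{F^+}$ gives $\Pi_eUG^F\psi=G^F_{ee}\Pi_eUv$. As a conditional mean of $G'_{ee}$, the block $G^F_{ee}$ is $\lesssim1$ outside an event of probability $N^{1-D}$. The average of $\|\Pi_eUG^F\psi\|^2$ over $e\notin F$ is at least $\|G^F\psi-\psi\|^2/n$. Therefore
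\[
\eta\int\E|\psi^*G^F\psi|^2\,d\phi\lesssim\eta N/k=k^{-1/10}.
\]

(The variance) By the Poincar\'e inequality in the phases of $\Theta$,
\[
\E|\psi^*(G'-G^F)\psi|^2\le C\,\E\sum_{e\in F}\|\Pi_eG'^*\psi\|^2\,\|\Pi_e(G'-1)\psi\|^2 .
\]
For $e\in F$, let $G''$ be obtained from $G'$ by setting $\Theta_e=1$. Then
\[
G'-G''=(\Theta_e-1)G'\Pi_e(G''-1)=(1-\overline{\Theta_e})G''\Pi_e(G'-1).
\]
Since $G'_{ee}\lesssim1$, we may replace $G'$ by $G''$ in both norms, at the cost of a factor $N^{o(1)}$. Take $e$ uniform in $F$. Given $F\setminus\{e\}$, it is uniform on the remaining edges and independent of $(\psi,G'')$. So the variance is $\lesssim k\,\E\avg_e\|v(e)\|^4$, summed over the two vectors $v=G''^*\psi$ and $v=(G''-1)\psi$.

The phases that define $G''$ are uniformly distributed. Let $\varphi''_j$ be the corresponding eigenvectors, and center the weights $\omega_j$ at $-N\phi$. Up to a phase on each block, $\sqrt N\eta\,v$ equals $f=\sum_jv_j\varphi_j''$ with $\sum_j|v_j|^2/\omega_j\le C$. Now $\avg_e\|f(e)\|^4\le C+|W(f,\bar f,f,\bar f)|$. By the Cauchy--Schwarz inequality, rotation invariance and Proposition \ref{prop:meso}, this has mean $\lesssim L^{1/2}$. Hence
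\[
\eta\int_{-2\phi_0}^{2\phi_0}\E|\psi^*(G'-G^F)\psi|^2\,d\phi\lesssim\frac{\eta\phi_0\,kL^{1/2}}{N^2\eta^4}=k^{-3/20}.
\]
Inserting the three estimates in \eqref{eq:atom} proves the lemma.
\end{proof}

\begin{prop}[Wick's rule]\label{prop:micro}
If $L_0$ is a sufficiently small fixed power of $N$, then
\[
\E\sum_{|\lambda_i|,|\lambda_j|\le L_0}\big(|W_{iijj}|+|W_{ijij}|\big)\lesssim\frac1{L_0},\qquad\E\sum_{|\lambda_i|\le L_0}|W_\chi(\varphi_i,\varphi_i)|\lesssim\frac1{L_0}.
\]
\end{prop}
\begin{proof}
Put $k=\lfloor L_0^{120}\rfloor$ and $L=k^{10}$. The interval $[-L/2,L/2]$ contains at least $L/(3L_0)$ disjoint translates of $[-L_0,L_0]$.

(The form $W_\chi$) By \eqref{eq:deriv} and Lemma \ref{lem:tails}, rotating $\theta$ by at most $L/N$ changes the coefficients of $W_\chi$ negligibly. So rotation invariance and Proposition \ref{prop:meso} give $\E\sum_{|\lambda_i|\le L_0}W_\chi(\varphi_i,\varphi_i)^2\lesssim L_0/L$. Now apply the Cauchy--Schwarz inequality.

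(The form $W$) We treat $W_{iijj}$. The proof for $W_{ijij}$ only reorders the tensor factors. Let $\mathcal T$ be the set of pairs $(i,j)$ with $|\lambda_i|,|\lambda_j|\le L/2$ and $|\lambda_i-\lambda_j|\le2L_0$. Regard $W$ as a linear functional on tensors, and define
\[
\Xi=\sum_{(i,j)\in\mathcal T}\operatorname{sign}(W_{iijj})\,\varphi_i\otimes\varphi_i\otimes\varphi_j\otimes\varphi_j,\qquad\text{so that}\quad W(\Xi)=\sum_{\mathcal T}|W_{iijj}|.
\]
Let $\Xi'$ be the same tensor for $\theta'$. Let $Q$ be the projection onto the span of the $\varphi_l$ with $|\lambda_l|\le L$, and put $W^Q=W\circ Q^{\otimes4}$. By Proposition \ref{prop:meso}, $\E\|W^Q\|^2\lesssim L$.

We first compare $W(\Xi')$ with $W^Q(\Xi')$. The matrix $U(\theta')-U(\theta)$ has $O(k)$ nonzero entries, so
\[
(e^{i\lambda_i'/N}-e^{i\lambda_l/N})\ip{\varphi_l}{\varphi_i'}=\ip{\varphi_l}{(U(\theta')-U(\theta))\varphi_i'}\lesssim k/N .
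\]
For $|\lambda_i'|\le L/2$ and $L<|\lambda_l|\le\pi N$, this gives $\ip{\varphi_l}{\varphi'_i}\lesssim k/|\lambda_l|$. By \eqref{eq:deloc}, the vector $(1-Q)\varphi_i'$ has entries $\lesssim k$, and its norm for $\ip\cdot\cdot$ is $\lesssim kL^{-1/2}$. So $W$ and $W^Q$ differ by $\lesssim k^4L^{-1/2}=1/k$ on each of the $\lesssim LL_0$ terms of $\Xi'$.

Given $F$ and the phases off $F$, the vectors $\theta$ and $\theta'$ are independent with the same law. Let $\bar\Xi$ be the common conditional mean of $\Xi$ and $\Xi'$. Then
\[
\E\|\bar\Xi\|^2=\E\ip\Xi{\Xi'}\le\E\sum_{(i,j)\in\mathcal T}\ \sum_{(i',j')\in\mathcal T'}\ip{\varphi_i}{\varphi'_{i'}}^2\ip{\varphi_j}{\varphi'_{j'}}^2 .
\]
For each $j$ there are $\lesssim L_0$ values of $i$, and for each $i'$ there are $\lesssim L_0$ values of $j'$. Also $\sum_{i'}\ip{\varphi_i}{\varphi'_{i'}}^2\le1$. So Lemma \ref{lem:noise} and rotation invariance give $\E\|\bar\Xi\|^2\lesssim L_0^2Lk^{-1/20}$. Since $\E W^Q(\Xi')=\E W^Q(\bar\Xi)$,
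\[
\E W(\Xi')\lesssim(\E\|W^Q\|^2)^{1/2}(\E\|\bar\Xi\|^2)^{1/2}+LL_0/k\lesssim LL_0k^{-1/40}.
\]
By rotation invariance, the window $[-L_0,L_0]$ contributes $\lesssim L_0^2k^{-1/40}\lesssim1/L_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:gaps} and \ref{thm:process}}\label{sec:proof}
\subsection{The loop equations}
For $w\in\C\setminus\R$ put
\[
\mathcal G(w)=\frac i2\,\frac{U+e^{iw/N}}{U-e^{iw/N}}=\sum_{j\in\Z}\frac{\varphi_j\varphi_j^\top}{\lambda_j-w},\qquad s(w)=\frac1N\Tr\mathcal G(w)=\sum_{j\in\Z}\frac1{\lambda_j-w}.
\]
The sums are taken symmetrically over the periodic extension. From here on primes denote derivatives.

\begin{prop}\label{prop:loop}
The function $s$ satisfies \eqref{eq:loop}. Hence $\sum_j\delta_{\lambda_j/2\pi}$ converges in law to $\mathrm{Sine}_1$.
\end{prop}
\begin{proof}
Fix $p$ and a compact subset of $\C\setminus\R$. The statement does not involve $D$, so we may take $D$ large in terms of $p$ and ignore the complement of $\Omega$. Let $L_0$ be as in Proposition \ref{prop:micro}, and use Corollary \ref{cor:Omega} with $L=L_0^{1/2}$. Write $a\approx b$ if $\E[1_\Omega|a-b|]\lesssim L^{-1/2}$. Define
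\[
Y_e(w)=\mathcal G(w)_{ee}-\alpha_e-s(w)\Sigma_e .
\]

(Averages of $Y_e$) Since $\mathcal G(-iL)=-i(G(e^{-L/N})-\frac12)$, Corollary \ref{cor:Omega} and (G4) give $s(-iL)+\frac i2\lesssim L^{-1/2}$ and $Y_e(-iL)\lesssim L^{-1/2}$. Put $f_j(w)=(\lambda_j-w)^{-1}-(\lambda_j+iL)^{-1}$. By \eqref{eq:deloc}, $\sum_j|f_j|\lesssim1$, and the terms with $|\lambda_j|>L_0$ contribute $\lesssim1/L$. So on $\Omega$ we have $s\lesssim1$, $Y_e\lesssim1$, and
\[
Y_e(w)-\sum_{|\lambda_j|\le L_0}f_j(w)\,y_j(e)\lesssim L^{-1/2},\qquad y_j(e):=\varphi_j(e)\varphi_j(e)^\top-\Sigma_e .
\]
By (G4), the three quantities
\[
\avg_e\Tr(\chi_ey_j),\qquad\avg_e\Tr y_i\Tr y_j-2a_2\delta_{ij},\qquad\avg_e\Tr(y_iy_j)-(a_1+a_2)\delta_{ij}
\]
are, up to negligible errors, signed sums of at most three of the terms bounded in Proposition \ref{prop:micro}. Also $\sum_{|\lambda_j|\le L_0}f_j(w)f_j(\tilde w)\approx s[w,\tilde w]$. Therefore
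\begin{equation}\label{eq:Y}
\begin{gathered}
\avg_e\Tr(\chi_eY_e(w))\approx0,\qquad\avg_e\Tr Y_e(w)\Tr Y_e(\tilde w)\approx2a_2\,s[w,\tilde w],\\
\avg_e\Tr(Y_e(w)^2)\approx(a_1+a_2)\,s'(w).
\end{gathered}
\end{equation}
By Cauchy's formula these relations may be differentiated in $w$ and $\tilde w$.

(Integration by parts) Let $\partial_e=\partial/\partial\theta_e$. From $\partial_eU=\frac i2(\Pi_eU+U\Pi_e)$ we get
\[
\partial_e\mathcal G=-\mathcal G\Pi_e\mathcal G-\tfrac14\Pi_e,\qquad\partial_es=-\Tr\mathcal G'_{ee}=-\Tr Y_e'-s'\Tr\Sigma_e .
\]
The block $\rr_{ee}$ does not depend on $\theta_e$, so $\partial_eg_e=ig_e(g_e-1)$. Equivalently,
\[
\partial_e\alpha_e=-\alpha_e^2+\tfrac14\Sigma_e^2-\tfrac14,\qquad\partial_e\Sigma_e=-\alpha_e\Sigma_e-\Sigma_e\alpha_e .
\]
Combining these formulas gives the exact identity
\begin{align*}
\partial_e\Tr Y_e={}&-\Tr(Y_e^2)-(s^2+\tfrac14)\Tr\Sigma_e^2+s'(\Tr\Sigma_e)^2\\
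&-2\Tr\big((\alpha_e+s\Sigma_e)Y_e\big)+\Tr\Sigma_e\Tr Y_e' .
\end{align*}
By \eqref{eq:Y} and (G4),
\begin{gather*}
\avg_e\partial_e\Tr Y_e(w_1)\approx-a_2\big(s(w_1)^2+\tfrac14+s'(w_1)\big),\\
\avg_e\Tr Y_e(w_1)\,\partial_es(w_j)\approx-2a_2\,\partial_{w_j}s[w_1,w_j].
\end{gather*}
Insert these in the identity
\[
\avg_e\E\,\partial_e\Big(\Tr Y_e(w_1)\prod_{j=2}^ps(w_j)\Big)=0
\]
and divide by $-a_2$. This gives \eqref{eq:loop}, and Theorem \ref{thm:BH} applies.
\end{proof}

\subsection{From eigenphases to the spectrum}
\begin{proof}[Proof of Theorem \ref{thm:process}]
Let $\mathcal Z(\theta)$ be the counting measure of the zeros of $x\mapsto\det(1-U(\theta+x\ell/N))$. All zeros are real, because $p_\Gamma$ is a Lee--Yang polynomial. So $\mathcal Z$ is vaguely continuous in $\theta$, by Hurwitz's theorem. The positive atoms of $\mathcal Z(0)$ are the points $2\pi x_j$. By the Kronecker--Weyl theorem, $\mathcal P_{\Gamma,\ell}$ exists, and its dilation by $2\pi$ has the law of $\mathcal Z(\theta)$ with $\theta$ uniform.

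(Proof of (1)) The eigenvalues of $U(\theta+x\ell/N)$ can be written as $e^{i\lambda_j(x)/N}$ with $\lambda_j$ real analytic. We extend this list periodically as before. The atoms of $\mathcal Z(\theta)$ are the zeros of these branches. Outside a discrete set of $x$, branches that meet coincide identically, and for any choice of eigenbasis
\[
\lambda_j'(x)=\ip{\varphi_j}{\ell\varphi_j}=\tfrac12W_\ell(\varphi_j,\varphi_j)+\tfrac12\avg_e\ell_e\Tr\Sigma_e\in(0,C_0].
\]
Fix $K>0$. Only branches with $|\lambda_j(0)|\le C_0K$ can vanish in $[-K,K]$, and there they satisfy $|\lambda_j(x)|\le2C_0K$. For every $x$ the vector $\theta+x\ell/N$ is uniform. So Proposition \ref{prop:micro} and (G4) give
\[
\E\sum_{|\lambda_j(0)|\le C_0K}\int_{-K}^K|\lambda_j'(x)-1|\,dx\longrightarrow0 .
\]
With probability tending to one, these increasing branches therefore satisfy $\lambda_j(x)=\lambda_j(0)+x+o(1)$, uniformly on $[-K,K]$. Hence $\mathcal Z(\theta)$ has the same limit law as $\sum_j\delta_{-\lambda_j(0)}$. Part (1) follows from Proposition \ref{prop:loop} and the reflection symmetry of $\mathrm{Sine}_1$.

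(Proof of (2)) Fix an integer $b\ge2$. In \eqref{eq:loop} take $p=2b-1$, with $w_1=\dots=w_{b-1}=i$ and the other $b$ arguments equal to $-i$. The leading term is $|s(i)|^{2b}$. The derivatives that occur are $O(\im s(i))$, so all other terms are $O((1+|s(i)|)^{2b-1})$. Hence $\E|s(i)|^{2b}$ is bounded uniformly in $N$. The number of atoms of $\mathcal Z(\theta)$ in $[-K,K]$ is at most $(1+C_0^2K^2)\im s(i)$, so all its moments are bounded. Part (2) follows from part (1) by uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
For $t>0$, let $E_{\Gamma,\ell}(t)$ be the probability that $\mathcal P_{\Gamma,\ell}$ has no point in $[0,t]$. This process and $\mathrm{Sine}_1$ are stationary, so almost surely they have no point at $0$ or $t$. Thus $E_{\Gamma,\ell}(t)$ is the density of the set of $X>0$ for which $[X,X+t]$ contains no $x_j$. Since the mean gap is one,
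\[
E_{\Gamma,\ell}(t)=\int(x-t)_+\,d\rho_{\Gamma,\ell}(x).
\]
By Theorem \ref{thm:process}, these convex functions converge pointwise to the smooth function $E_1$. So their right derivatives converge too. That is,
\[
\rho_{\Gamma,\ell}((t,\infty))\longrightarrow-E_1'(t)=\rho_{\rm GOE}((t,\infty))\qquad\text{for all }t>0 .\qedhere
\]
\end{proof}

\end{document}
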